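\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Marstrand's theorem for arbitrary norms]{Marstrand's density theorem for arbitrary norms and non-radial regularizing transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundary behavior of regularizing transforms $\mu\ast\varphi_r$ of positive measures on $\R^n$, for kernels that are even but need not be radial or differentiable. We show that if the transform is asymptotic to a non-zero multiple of $r^{\alpha-n}L(r)$ at each point of a set of positive measure, with $L$ slowly varying, and if a natural Tauberian bound holds, then $\alpha$ is an integer and $\mu$ has flat tangent measures.

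As a consequence, Marstrand's density theorem holds for \emph{every} norm on $\R^n$, in all dimensions and for all exponents. For non-integral exponents we obtain a gap between the upper and lower densities that does not depend on the norm. We also prove that a measure with a density is nearly flat at almost all scales, and we give an application to Cauchy problems.
\end{abstract}
\maketitle

\section{Introduction}

This article deals with a Tauberian problem from geometric measure theory: which rates of growth can the averages of a measure have at its typical points? Our setting comes from the work of Pilipovi\'c and Vindas \cite{PV} on regularizing transforms of vector-valued distributions, which we connect with the density theorems of Marstrand and Preiss.

Let $\mu$ be a positive measure on $\R^n$ and let $\varphi_r=r^{-n}\varphi(\cdot/r)$. Given $\alpha\geq0$, we normalize the regularizing transform of $\mu$ as
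\begin{equation}\label{eqD}
D^{\mu}_{\varphi}(x,r):=r^{n-\alpha}(\mu\ast\varphi_r)(x)=\frac{1}{r^{\alpha}}\int\varphi\left(\frac{x-z}{r}\right)\mathrm{d}\mu(z).
\end{equation}
When $\varphi$ is the characteristic function of the unit ball of a norm $N$, this is the density ratio $r^{-\alpha}\mu(B_N(x,r))$. We have three aims:
\begin{enumerate}
\item[\textbf{1.}] To prove, for an \emph{arbitrary} norm $N$, that if
\begin{equation}\label{eqdens}
0<\lim_{r\to0^+}\frac{\mu(B_N(x,r))}{r^{\alpha}}<\infty
\end{equation}
on a set of positive $\mu$-measure, then $\alpha$ is an integer.
\item[\textbf{2.}] To obtain the same conclusion for a wide class of non-radial kernels in (\ref{eqD}).
\item[\textbf{3.}] To describe the scaling limits of $\mu$ under these hypotheses.
\end{enumerate}

For the Euclidean norm, \textbf{1} is Marstrand's theorem \cite{Mar}. It is the first step toward Preiss's theorem \cite{Pre}, according to which (\ref{eqdens}) implies rectifiability. Whether the roundness of the ball matters is a long-standing question. Lorent \cite{Lor} proved \textbf{1} when the unit ball is a polytope and $\alpha\leq2$. Del Nin and Merlo \cite{DM} proved it for all norms in the plane. To the best of our knowledge, the problem has remained open for general norms in every dimension $n\geq3$. We solve it in Theorem \ref{thnorm}.

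Let us explain the difficulty. By passing to tangent measures one is led to \emph{uniform} measures $\nu$, those with $\nu(B_N(x,r))=r^\alpha$ for all $x\in\supp\nu$ and $r>0$. In the Euclidean case there are two ways to go on. Marstrand's argument (cf.\ \cite[Chap.~14]{Mat}) blows up at a point where a ball touches the support, and then uses a barycenter, whose normal component has a sign. This sign comes from the orthogonal projection onto a hyperplane, and for $n\geq3$ only Euclidean norms have contractive projections onto all hyperplanes. Kirchheim and Preiss \cite{KP} use a Gaussian kernel to show that the support is an analytic variety. That conclusion is false for the maximum norm (Example \ref{exgraph}).

We proceed differently, in a way that parallels two ideas from \cite{PV}. The first is that a Tauberian bound lets one pass from the kernel in the hypothesis to other kernels, with no symmetry required of either. The second is to treat all base points at once, by regarding the translates of a distribution as a single distribution with values in a Banach space. Our Banach space is $L^\infty(\nu)$, and our new kernel is the matrix $-t\otimes\nabla\varphi(t)$. As $r\to0^+$, the corresponding transform has a weak-$\ast$ limit point $T\in L^\infty(\nu)$. For a suitably chosen $\nu$ we prove that $T\nu$ is divergence free, and deduce that $T(x)$ is a \emph{projection of trace $\alpha$}. Hence $\alpha$ is an integer.

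Several ingredients have known origins. The alternative between a vanishing first moment and a support close to a hyperplane goes back to Marstrand. Writing antisymmetric pair interactions as the divergence of a stress tensor is the device of Irving and Kirkwood \cite{IK}. That the blow-ups of a divergence free matrix-valued measure have translation invariances is a standard tool for varifolds \cite{All,AS,DDG}. The new point is that a density, with respect to any norm, produces such a tensor with exactly the required algebraic properties.

\subsection{Outline of Contents}
Section \ref{sprel} collects facts on tangent measures and convex functions. In Section \ref{sreg} we introduce admissible kernels and $\varphi$-uniform measures. Section \ref{sab} contains the Abelian results. The core of the article is Section \ref{sflat}, which characterizes the flat $\varphi$-uniform measures. The Tauberian theorems that achieve \textbf{1} and \textbf{2} follow in Section \ref{stau}. Section \ref{sapp} addresses \textbf{3} and gives applications, and Section \ref{sext} discusses the scope of the method.

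\section{Notation and Preliminaries}\label{sprel}

Measures are positive Radon measures, and $\nu_j\to\nu$ means convergence on compactly supported continuous functions. We write $|x|$ for the Euclidean norm, $B(x,r)$ for open Euclidean balls, and $B_N(x,r)=\{z:N(z-x)<r\}$. A function is \emph{rapidly decreasing} if it is $O((1+|t|)^{-k})$ for every $k$.

The exponent $\alpha\geq0$ is fixed throughout. The letter $L$ stands for a slowly varying function at the origin, that is, a positive measurable function with $L(sr)/L(r)\to1$ as $r\to0^+$ for each $s>0$.

\subsection{Tangent Measures}
We set
$$\mu_{x,r}(S):=r^{-\alpha}\mu(x+rS).$$
A non-zero measure $\nu$ belongs to $\Tan(\mu,x)$ if $c_j\mu_{x,r_j}\to\nu$ for some $c_j>0$ and $r_j\to0^+$. A measure is \emph{flat of dimension $m$} if it is a positive multiple of the $m$-dimensional Hausdorff measure on an $m$-dimensional linear subspace.

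We need the Lebesgue--Besicovitch differentiation theorem \cite[Chap.~2]{Mat} and the following two facts.
\begin{enumerate}
\item[(T1)] Let $x$ be a $\mu$-density point of the Borel set $S$, and let $c_j\mu_{x,r_j}\to\nu$. Then each $u\in\supp\nu$ is a limit of points $u_j$ with $x+r_ju_j\in S$. Indeed, the rescalings of the part of $\mu$ outside $S$ tend to zero.
\item[(T2)] For $\mu$-almost every $x$, one has $\Tan(\nu,u)\subseteq\Tan(\mu,x)$ for all $\nu\in\Tan(\mu,x)$ and $u\in\supp\nu$. This is due to Preiss; see \cite[Thm.~14.16]{Mat}.
\end{enumerate}

\subsection{Convex Functions}
A singular measure may live on the set where a convex function is not differentiable. The next lemma, which is in the spirit of Zaj\'{\i}\v{c}ek's description of that set \cite{Zaj}, says when this can happen.

\begin{lemma}\label{lconvex}
Let $F$ be convex on $\R^n$ and let $\nu$ be a measure. For $\nu$-almost every $x$, either $F$ is differentiable at $x$, or there is a linear hyperplane that supports all elements of $\Tan(\nu,x)$.
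\end{lemma}
\begin{proof}
For $p,q\in\mathbb{Q}^n$ and rational $\varepsilon>0$, let $S$ be the closed set of points at which the subdifferential $\partial F$ meets both closed balls of radius $\varepsilon$ about $p$ and $q$. Monotonicity of $\partial F$ gives $(p-q)\cdot(x-x')\geq-2\varepsilon|x-x'|$ for $x,x'\in S$. Exchanging $x$ and $x'$, we get
$$|(p-q)\cdot(x-x')|\leq2\varepsilon|x-x'|,\qquad x,x'\in S.$$
There are countably many such sets, so almost every $x$ is a density point of all those that contain it. Suppose that $F$ is not differentiable at such a point, and take $p_0\neq q_0$ in $\partial F(x)$. If $|p-p_0|\leq\varepsilon$ and $|q-q_0|\leq\varepsilon$, then (T1) shows that every tangent measure at $x$ is supported in $\{u:|(p-q)\cdot u|\leq2\varepsilon|u|\}$. Letting $\varepsilon\to0^+$, we obtain the hyperplane $(p_0-q_0)^\perp$.
\end{proof}

\section{Regularizing Transforms of Measures}\label{sreg}

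We use (\ref{eqD}) for any rapidly decreasing Borel kernel $\rho$, which may be vector or matrix-valued. Note that
\begin{equation}\label{eqscale}
D^{\mu_{x,r}}_\rho(u,s)=D^\mu_\rho(x+ru,rs).
\end{equation}

\begin{proposition}\label{pbasic}\
\begin{itemize}
\item[(i)] If $\mu(B(x,r))\leq Ar^\alpha$ for all $r>0$, then
\begin{equation}\label{eqclass}
|D^\mu_\rho(x,r)|\leq C_\alpha A\sup_{t}(1+|t|)^{\alpha+1}|\rho(t)|,\qquad r>0.
\end{equation}
\item[(ii)] Let $\nu_j\to\nu$, with $\nu_j(B(0,R))\leq CR^{\alpha+1}$ for all $j$ and $R\geq1$. If $\rho$ is continuous and $u_j\to u$, then $D^{\nu_j}_\rho(u_j,s)\to D^\nu_\rho(u,s)$ for each $s>0$.
\end{itemize}
\end{proposition}
\begin{proof}
Split the integrals over dyadic annuli. This gives (i) directly. In (ii) it shows that the tails are uniformly small, and on compact sets the integrands converge uniformly.
\end{proof}

\subsection{Admissible Kernels}

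\begin{definition}
An even function $\varphi:\R^n\to\R$ is admissible if $\varphi=\varphi_0+\psi_1-\psi_2$, where
\begin{itemize}
\item[(i)] $\varphi_0\in C^1(\R^n)$, and $\varphi_0$ and $\nabla\varphi_0$ are rapidly decreasing;
\item[(ii)] $\psi_1,\psi_2$ are convex on $\R^n$, and $\psi_1-\psi_2$ has compact support.
\end{itemize}
\end{definition}

If $\varphi$ is admissible, so are $-\varphi$ and the restrictions of $\varphi$ to linear subspaces. We set $\nabla\varphi(t)=0$ wherever $\varphi$ is not differentiable. Then $\nabla\varphi$ is an \emph{odd}, rapidly decreasing Borel function. The local Lipschitz constant of $\varphi$ is rapidly decreasing as well, and this provides the domination needed below for differentiating under integral signs.

\begin{example}\emph{Test functions.} Every real even $\varphi\in\mathcal S(\R^n)$ is admissible. It may change sign, and it may be a wavelet.
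\end{example}

\begin{example}\emph{The tent over a norm.} For any norm $N$, the kernel
\begin{equation}\label{eqtent}
\varphi_N(t):=(1-N(t))_+=\max\{N(t),1\}-N(t)
\end{equation}
is admissible.
\end{example}

\subsection{$\varphi$-uniform Measures}

\begin{definition}
Let $\varphi$ be admissible and $A>0$. The class $\U=\U(\varphi,\alpha,A)$ of $\varphi$-uniform measures consists of those $\nu$ such that
\begin{equation}\label{equnif}
D^\nu_\varphi(x,r)=1\quad\text{and}\quad\nu(B(x,r))\leq Ar^\alpha
\end{equation}
for all $x\in\{0\}\cup\supp\nu$ and $r>0$. A blow-up of $\nu\in\U$ at $x\in\supp\nu$ is a limit of measures $\nu_{x,r_j}$ with $r_j\to0^+$.
\end{definition}

\begin{lemma}\label{lU}
There is $a>0$ such that each $\nu\in\U$ satisfies $\nu(B(x,r))\geq ar^\alpha$ for $x\in\{0\}\cup\supp\nu$ and $r>0$. In particular $0\in\supp\nu$. Blow-ups exist at every $x\in\supp\nu$, and they belong to $\U\cap\Tan(\nu,x)$.
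\end{lemma}
\begin{proof}
By (\ref{eqclass}), for large $R$ the part of $\varphi$ outside $B(0,R)$ contributes at most $1/2$ to $D^\nu_\varphi(x,r)$. Hence $\|\varphi\|_\infty\,\nu(B(x,Rr))\geq r^\alpha/2$, which is the lower bound.

By (\ref{eqscale}), $\nu_{x,r}\in\U$ for $x\in\supp\nu$. The class $\U$ is bounded on compact sets, so it remains to see that it is closed. Let $\nu_j\to\nu$ with $\nu_j\in\U$. Every $u\in\{0\}\cup\supp\nu$ is a limit of points $u_j\in\supp\nu_j$. Proposition \ref{pbasic}(ii) gives $D^\nu_\varphi(u,s)=1$, and
$$\nu(B(u,s))\leq\liminf_{j\to\infty}\nu_j(B(u_j,s'))\leq A(s')^\alpha$$
for every $s'>s$.
\end{proof}

\begin{example}\label{exgraph}\emph{Lipschitz graphs.} Let $N$ be the maximum norm, and let $g:\R^m\to\R^{n-m}$ be $1$-Lipschitz for the maximum norms, with $g(0)=0$. The lift $\nu$ of Lebesgue measure to the graph of $g$ satisfies $\nu(B_N(x,r))=(2r)^m$ on its support. So a multiple of $\nu$ is $\varphi_N$-uniform with $\alpha=m$, although the graph need not be smooth on any open set.
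\end{example}

\section{Abelian Results}\label{sab}

We first pass from densities to the transform with kernel (\ref{eqtent}). Let $\underline\Theta_N(x)$ and $\overline\Theta_N(x)$ be the lower and upper limits of
$$\frac{\mu(B_N(x,r))}{r^\alpha L(r)}\qquad\text{as }r\to0^+.$$
For the Euclidean norm we omit the subscript. Similarly, $\underline D_\varphi(x)$ and $\overline D_\varphi(x)$ are the lower and upper limits of $D^\mu_\varphi(x,r)/L(r)$.

\begin{proposition}\label{pabel}
If $\overline\Theta_N(x)<\infty$, then
$$\frac{\underline\Theta_N(x)}{\alpha+1}\leq\underline D_{\varphi_N}(x)\leq\overline D_{\varphi_N}(x)\leq\frac{\overline\Theta_N(x)}{\alpha+1}.$$
\end{proposition}
\begin{proof}
We have
\begin{equation}\label{eqlayer}
\frac{D^\mu_{\varphi_N}(x,r)}{L(r)}=\int_0^1\frac{\mu(B_N(x,sr))}{r^\alpha L(r)}\dd s.
\end{equation}
The integrand is at most its value at $s=1$, which stays bounded. Its lower and upper limits are $s^\alpha\underline\Theta_N(x)$ and $s^\alpha\overline\Theta_N(x)$. Fatou's lemma gives both inequalities.
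\end{proof}

Next, the behavior of the transform along the vertical ray at a typical point is inherited by the scaling limits, at \emph{all} points of their supports. The argument is the usual one for densities \cite[Chap.~14]{Mat}.

\begin{proposition}\label{pblow}
Let $\mu$ be finite and let $\varphi$ be admissible. For $\mu$-almost every $x$ with $\overline\Theta(x)<\infty$, the measures $\mu_{x,r}/L(r)$ have limit points as $r\to0^+$, and each limit point $\nu$ satisfies
$$\nu(B(u,s))\leq\overline\Theta(x)s^\alpha,\qquad\underline D_\varphi(x)\leq D^\nu_\varphi(u,s)\leq\overline D_\varphi(x),$$
for all $u\in\{0\}\cup\supp\nu$ and $s>0$.
\end{proposition}
\begin{proof}
Put $\sigma_r=\mu_{x,r}/L(r)$. For small $r_0$ we claim that
$$\sigma_r(B(0,R))\leq CR^{\alpha+1},\qquad R\geq1,\ r\leq r_0.$$
If $Rr\leq r_0$, this follows from $\overline\Theta(x)<\infty$ and Potter's bound $L(Rr)\leq CRL(r)$ \cite[Thm.~1.5.6]{BGT}. If $Rr>r_0$, it follows from $\mu(\R^n)<\infty$ and $1/L(r)=O(1/r)$. Thus limit points exist, $\underline D_\varphi(x)$ and $\overline D_\varphi(x)$ are finite, and Proposition \ref{pbasic}(ii) is applicable.

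For rational $A,b_1,b_2$ and integers $k\geq1$, let $S$ be the closed set of those $z$ for which
$$\mu(B(z,r))\leq Ar^\alpha L(r),\qquad b_1\leq\frac{D^\mu_\varphi(z,r)}{L(r)}\leq b_2,\qquad0<r<1/k.$$
Almost every $x$ is a density point of all such sets that contain it. Fix such an $x$, and take $A>\overline\Theta(x)$, $b_1<\underline D_\varphi(x)$, and $b_2>\overline D_\varphi(x)$. Then $x\in S$ for large $k$.

Let $\sigma_{r_j}\to\nu$ and $u\in\{0\}\cup\supp\nu$. By (T1) there are $u_j\to u$ with $x+r_ju_j\in S$. In view of (\ref{eqscale}) and the slow variation of $L$, we have for each $s>0$
$$\sigma_{r_j}(B(u_j,s))\leq(A+o(1))s^\alpha,\qquad b_1-o(1)\leq D^{\sigma_{r_j}}_\varphi(u_j,s)\leq b_2+o(1).$$
Pass to the limit as in Lemma \ref{lU}, and then let $A,b_1,b_2$ tend to their extreme values.
\end{proof}

\section{Characterization of Flat $\varphi$-uniform Measures}\label{sflat}

To $\nu\in\U$ we attach two linear subspaces: the span $W(\nu)$ of $\supp\nu$, and
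$$V(\nu):=\{v\in\R^n:\ \partial_v\nu=0\text{ in }\mathcal D'(\R^n)\}.$$
Thus $V(\nu)$ is the largest subspace under whose translations $\nu$ is invariant. Every blow-up $\nu'$ of $\nu$ satisfies
\begin{equation}\label{eqchain}
V(\nu)\subseteq V(\nu')\subseteq W(\nu')\subseteq W(\nu).
\end{equation}
The main result of this section says that a non-flat measure cannot keep both subspaces under blow-up.

\begin{theorem}\label{thflat}
Let $\nu\in\U(\varphi,\alpha,A)$. Suppose that at $\nu$-almost every point there is a blow-up $\nu'$ with
\begin{equation}\label{eqH}
V(\nu')=V(\nu)\quad\text{and}\quad W(\nu')=W(\nu).
\end{equation}
Then $\alpha$ is an integer and $\nu$ is flat of dimension $\alpha$.
\end{theorem}

The converse is obvious. If $W(\nu)=\{0\}$, then $\nu$ is a point mass and (\ref{equnif}) forces $\alpha=0$. Otherwise we replace $\R^n$ by $W(\nu)$ and $\varphi$ by its restriction. Until the theorem is proved, we therefore assume its hypotheses together with $W(\nu)=\R^n$, and we write $V=V(\nu)$.

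\subsection{Vanishing of the Gradient}

\begin{lemma}\label{lgrad}
Fix $r>0$. For $\nu$-almost every $x$, the kernel $\varphi$ is differentiable at $(x-z)/r$ for $\nu$-almost every $z$, and
\begin{equation}\label{eqgrad}
\int\nabla\varphi\left(\frac{x-z}{r}\right)\mathrm{d}\nu(z)=0.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to consider $x\in B(0,R)$. Choose $R'$ so large that $\psi_1-\psi_2$ vanishes near $(x-z)/r$ whenever $|x|<R$ and $|z|\geq R'$. The functions
$$F_i(x)=\int_{B(0,R')}\psi_i\left(\frac{x-z}{r}\right)\mathrm{d}\nu(z),\qquad i=1,2,$$
are convex on $\R^n$. At almost every point some blow-up is not supported in a linear hyperplane, by (\ref{eqH}). Lemma \ref{lconvex} then shows that $F_1$ and $F_2$ are differentiable $\nu$-almost everywhere.

Let $x\in\supp\nu$ be a point of differentiability of both functions at which (\ref{eqH}) holds. Denote one-sided directional derivatives by a prime, and write $t=(x-z)/r$. For each coordinate vector $e$,
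$$0=F_i'(x;e)+F_i'(x;-e)=\frac1r\int_{B(0,R')}\bigl(\psi_i'(t;e)+\psi_i'(t;-e)\bigr)\dd\nu(z).$$
The integrand is non-negative by convexity, so it vanishes for almost every $z$. A convex function whose partial derivatives exist at a point is differentiable there. This proves the first assertion.

On $B(0,R)$, the function $F=r^\alpha D^\nu_\varphi(\cdot,r)$ differs from $F_1-F_2$ by a $C^1$ function. Hence it is differentiable at $x$, and by dominated convergence $r\nabla F(x)$ is the integral in (\ref{eqgrad}). Now $F$ is constant on $\supp\nu$. If $u$ lies in the support of a blow-up $\nu'=\lim\nu_{x,s_j}$, there are $u_j\to u$ with $x+s_ju_j\in\supp\nu$, and so $\nabla F(x)\cdot u=0$. For the blow-up in (\ref{eqH}) these vectors span $\R^n$. Therefore $\nabla F(x)=0$.
\end{proof}

\subsection{A Matrix-valued Transform}
Define the matrix-valued kernel $\Psi$ by
$$\Psi(t)e=-(\nabla\varphi(t)\cdot e)\,t,\qquad e\in\R^n,$$
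and set $T_r(x):=D^\nu_\Psi(x,r)$. The estimate (\ref{eqclass}) holds at all points of $\supp\nu$ with the same constant. In the language of \cite{PV}, the $L^\infty(\nu)$-valued distribution $\rho\mapsto\nu\ast\rho$ is weak-asymptotically bounded at the origin. In particular,
\begin{equation}\label{eqbound}
\sup_{r>0}\|T_r\|_{L^\infty(\nu)}<\infty.
\end{equation}

\begin{lemma}\label{lalg}
Fix $r>0$. For $\nu$-almost every $x$,
\begin{equation}\label{eqalg}
\tr T_r(x)=\alpha\quad\text{and}\quad T_r(x)e=e\ \text{ for all }e\in V.
\end{equation}
\end{lemma}
\begin{proof}
Take $x\in\supp\nu$ as in Lemma \ref{lgrad}, and write $t=(x-z)/r$. We may differentiate the identity $\int\varphi((x-z)/s)\dd\nu(z)=s^\alpha$ under the integral sign at $s=r$. The result is
$$-\int t\cdot\nabla\varphi(t)\dd\nu(z)=\alpha r^\alpha,$$
which is the first relation.

If $e\in V$, the invariance of $\nu$ shows that
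$$\int(t+se)\,\varphi(t+se)\dd\nu(z)$$
does not depend on $s\in\R$. Its derivative at $s=0$ is
$$e\int\varphi(t)\dd\nu(z)+\int(\nabla\varphi(t)\cdot e)\,t\dd\nu(z)=r^\alpha\bigl(e-T_r(x)e\bigr).$$
This gives the second relation.
\end{proof}

The next lemma is the only place where we use that $\varphi$ is even.

\begin{lemma}\label{ldiv}
For every $\chi\in\mathcal D(\R^n)$ and $e\in\R^n$,
\begin{equation}\label{eqdiv}
\int\nabla\chi(x)\cdot T_r(x)e\dd\nu(x)=O(r).
\end{equation}
\end{lemma}
\begin{proof}
Let $k(x,z)=\nabla\varphi((x-z)/r)\cdot e$, so that $k(z,x)=-k(x,z)$. By (\ref{eqgrad}), the integral of $\chi(x)k(x,z)$ with respect to $\nu\times\nu$ is zero. It converges absolutely by (\ref{eqclass}). Exchanging the variables, the same holds for $\chi(z)k(x,z)$. Hence
\begin{equation}\label{eqsym}
\iint(\chi(x)-\chi(z))\,k(x,z)\dd\nu(z)\dd\nu(x)=0.
\end{equation}
With $K=\supp\chi$, Taylor's formula gives
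$$|\chi(x)-\chi(z)-\nabla\chi(x)\cdot(x-z)|\leq C|x-z|^2\bigl(\mathbf 1_K(x)+\mathbf 1_K(z)\bigr).$$
The linear term contributes
$$-r^{\alpha+1}\int\nabla\chi(x)\cdot T_r(x)e\dd\nu(x)$$
to (\ref{eqsym}). By (\ref{eqclass}), applied to the kernel $|t|^2|\nabla\varphi(t)|$, the remainder contributes at most $C'r^{\alpha+2}\nu(K)$. Division by $r^{\alpha+1}$ yields (\ref{eqdiv}).
\end{proof}

\subsection{Passage to the Limit}

\begin{proof}[Proof of Theorem \ref{thflat}]
By (\ref{eqbound}) there are $r_j\to0^+$ such that $T_{r_j}$ converges weak-$\ast$ in $L^\infty(\nu)$ to a matrix field $T$. The conditions (\ref{eqalg}) are affine, so $T$ satisfies them almost everywhere. Lemma \ref{ldiv} gives
\begin{equation}\label{eqdivT}
\int\nabla\chi\cdot Te\dd\nu=0,\qquad\chi\in\mathcal D(\R^n),\ e\in\R^n.
\end{equation}
Choose a $\nu$-Lebesgue point $x_0$ of $T$ at which $T$ satisfies (\ref{eqalg}), and at which some blow-up $\nu'=\lim\nu_{x_0,s_j}$ satisfies (\ref{eqH}). Apply (\ref{eqdivT}) to $\chi((\cdot-x_0)/s_j)$ and multiply by $s_j^{1-\alpha}$. Since
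$$s_j^{-\alpha}\int_{B(x_0,Rs_j)}|T-T(x_0)|\dd\nu\to0\qquad\text{for each }R>0,$$
we obtain in the limit
$$\int\nabla\chi\cdot T(x_0)e\dd\nu'=0.$$
This means that $T(x_0)e\in V(\nu')=V$ for every $e\in\R^n$. So $T(x_0)$ maps $\R^n$ into $V$ and is the identity on $V$. It is a projection onto $V$, and consequently
$$\alpha=\tr T(x_0)=\dim V.$$

It remains to show that $V=\R^n$. By invariance, $\nu$ is the product of Lebesgue measure on $V$ and a measure $\lambda$ on $V^\perp$. Since $\dim V=\alpha$, the lower bound in Lemma \ref{lU} gives $\lambda(B(w,r))\geq c>0$ for all $w\in\supp\lambda$ and $r>0$. Thus every point of $\supp\lambda$ is an atom of mass at least $c$, and $\supp\lambda$ is discrete. All blow-ups of $\nu$ are therefore supported in $V$, and (\ref{eqH}) yields $V=W(\nu)$.
\end{proof}

\begin{corollary}\label{cflat}
Let $\mathcal F\subseteq\U(\varphi,\alpha,A)$ be a non-empty family that contains all blow-ups of its members. Then $\alpha\in\{0,1,\dots,n\}$, and $\mathcal F$ contains a flat measure of dimension $\alpha$. In particular, $\U(\varphi,\alpha,A)$ is empty when $\alpha$ is not an integer.
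\end{corollary}
\begin{proof}
Take $\nu\in\mathcal F$ for which $\dim W(\nu)-\dim V(\nu)$ is least. By (\ref{eqchain}), every blow-up of $\nu$ satisfies (\ref{eqH}), so Theorem \ref{thflat} applies. For the last assertion take $\mathcal F=\U$, which is allowed by Lemma \ref{lU}.
\end{proof}

\section{Tauberian Theorems}\label{stau}

\subsection{General Kernels}

\begin{theorem}\label{thkernel}
Let $\varphi$ be admissible, let $\mu$ be a finite measure, and let $E$ be a Borel set with $\mu(E)>0$. Suppose that for each $x\in E$ the limit
\begin{equation}\label{eqlim}
\ell(x)=\lim_{r\to0^+}\frac{(\mu\ast\varphi_r)(x)}{r^{\alpha-n}L(r)}
\end{equation}
exists and is not zero, and that the Tauberian estimate
\begin{equation}\label{eqtaub}
\limsup_{r\to0^+}\frac{\mu(B(x,r))}{r^\alpha L(r)}<\infty
\end{equation}
holds. Then $\alpha\in\{0,1,\dots,n\}$, and at $\mu$-almost every $x\in E$ the set $\Tan(\mu,x)$ contains a flat measure of dimension $\alpha$.
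\end{theorem}
\begin{proof}
Let $x\in E$ be a point at which (T2) and Proposition \ref{pblow} hold. Replacing $\varphi$ by $-\varphi$ if necessary, we may assume that $\ell(x)>0$. If $\nu$ is a limit point of $\mu_{x,r}/L(r)$, then $\nu/\ell(x)\in\U(\varphi,\alpha,A)$ for some $A$. Hence
$$\mathcal F=\U(\varphi,\alpha,A)\cap\Tan(\mu,x)$$
is not empty. By Lemma \ref{lU} and (T2), it contains all blow-ups of its members. Now apply Corollary \ref{cflat}.
\end{proof}

The condition $\ell(x)\neq0$ cannot be dropped. To see this, place a Cantor measure on a line through the origin in $\R^2$, and take a kernel that vanishes on that line.

\subsection{Arbitrary Norms}
For densities the Tauberian estimate is automatic, and we arrive at the solution of problem \textbf{1}.

\begin{theorem}\label{thnorm}
Let $N$ be any norm on $\R^n$ and let $\mu$ be a Radon measure. Suppose that
$$0<\lim_{r\to0^+}\frac{\mu(B_N(x,r))}{r^\alpha L(r)}<\infty$$
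at every point of a Borel set $E$ with $\mu(E)>0$. Then $\alpha$ is an integer, and $\mu$ has a flat tangent measure of dimension $\alpha$ at $\mu$-almost every point of $E$.
\end{theorem}
\begin{proof}
The statement is local, so we may assume that $\mu$ is finite. The equivalence of norms gives (\ref{eqtaub}). Proposition \ref{pabel} gives (\ref{eqlim}) for the admissible kernel $\varphi_N$, with $\ell(x)>0$. The result follows from Theorem \ref{thkernel}.
\end{proof}

For a non-integral exponent, the density ratio must oscillate by a definite factor, which is the same for all norms.

\begin{theorem}\label{thgap}
Let $L\equiv1$ and suppose that $\alpha$ is not an integer. There is $\omega=\omega(n,\alpha)>1$ such that, for every norm $N$ and every Radon measure $\mu$ on $\R^n$,
$$\overline\Theta_N(x)\geq\omega\,\underline\Theta_N(x)\qquad\text{for $\mu$-almost every }x.$$
\end{theorem}
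\begin{proof}
Otherwise, for each $j\geq1$ there are a norm $N_j$ and a measure $\mu_j$, which we may take finite, such that
$$\overline\Theta_{N_j}<(1+1/j)\,\underline\Theta_{N_j}$$
on a set of positive $\mu_j$-measure. Both densities are positive and finite on that set. After a linear change of variables, John's theorem allows us to assume that $|t|\leq N_j(t)\leq\sqrt n\,|t|$.

Apply Propositions \ref{pabel} and \ref{pblow} at a suitable point $x$ of that set, and multiply the limit measure by $(\alpha+1)/\underline\Theta_{N_j}(x)$. We obtain $\nu_j$ such that
$$\nu_j(B(u,s))\leq As^\alpha,\qquad1\leq D^{\nu_j}_{\varphi_{N_j}}(u,s)\leq1+\frac1j,$$
for $u\in\{0\}\cup\supp\nu_j$ and $s>0$, where $A=2(\alpha+1)n^{\alpha/2}$.

Along a subsequence, $\nu_j\to\nu$ and $N_j$ converges locally uniformly to a norm $N$. The kernels $\varphi_{N_j}$ vanish outside the Euclidean unit ball and converge uniformly to $\varphi_N$. The argument of Lemma \ref{lU} then shows that $\nu\in\U(\varphi_N,\alpha,A)$, which contradicts Corollary \ref{cflat}.
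\end{proof}

\section{Applications}\label{sapp}

In this section $L\equiv1$ and $0\leq\alpha\leq n$.

\subsection{Flatness at Almost All Scales}
Theorem \ref{thkernel} produces flat limits along some sequence of scales. We now show that almost all scales have this property, even under a weaker hypothesis. For a bounded measurable function $g$ on $(0,1]$, write
$$\Lambda_\varepsilon g=\frac1{|\log\varepsilon|}\int_\varepsilon^1g(r)\frac{\mathrm{d}r}{r}.$$
A set of scales has \emph{logarithmic density zero} if these means of its characteristic function tend to $0$ as $\varepsilon\to0^+$.

Let $P_{x,\varepsilon}$ be the distribution of $\mu_{x,r}$ when $r$ is chosen according to $\Lambda_\varepsilon$. The weak limit points of $P_{x,\varepsilon}$ as $\varepsilon\to0^+$ are called the $\alpha$-dimensional tangent measure distributions of $\mu$ at $x$. They are invariant under the maps $\nu\mapsto\nu_{0,r}$. M\"orters and Preiss \cite{MP} proved that, at $\mu$-almost every $x$, each of them satisfies the Palm formula
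\begin{equation}\label{eqpalm}
\iint G(\nu,u)\dd\nu(u)\dd P(\nu)=\iint G(\nu_{u,1},-u)\dd\nu(u)\dd P(\nu)
\end{equation}
for all Borel functions $G\geq0$.

\begin{theorem}\label{thscales}
Let $\varphi$, $\mu$, and $E$ be as in Theorem \ref{thkernel}. Suppose that at each $x\in E$ the estimate (\ref{eqtaub}) holds and, in place of (\ref{eqlim}),
\begin{equation}\label{eqmean}
\lim_{\varepsilon\to0^+}\Lambda_\varepsilon\left|D^\mu_\varphi(x,\cdot)-\ell(x)\right|=0\qquad\text{for some }\ell(x)\neq0.
\end{equation}
Then $\alpha$ is an integer. Moreover, for $\mu$-almost every $x\in E$ and every open set $\mathcal O$ of measures that contains all flat measures of dimension $\alpha$, the set $\{r:\mu_{x,r}\notin\mathcal O\}$ has logarithmic density zero.
\end{theorem}
\begin{proof}
Fix $x\in E$ at which (\ref{eqpalm}) holds. We may assume that $\ell=\ell(x)>0$. For some $A$, all $\mu_{x,r}$ lie in the compact metrizable set
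$$\mathcal K=\{\nu:\ \nu(B(0,s))\leq As^\alpha\text{ for all }s>0\}.$$
So tangent measure distributions exist at $x$. Let $P$ be one of them.

The function $\nu\mapsto D^\nu_\varphi(0,1)$ is continuous on $\mathcal K$, and by (\ref{eqmean}) it equals $\ell$ almost surely. Let $\mathcal G$ be the Borel set of those $\nu\in\mathcal K$ such that $D^\nu_\varphi(0,s)=\ell$ for all $s>0$, and such that $\nu_{0,r_j}\to\nu$ for some $r_j\to0^+$. The invariance of $P$, continuity in $s$, and Poincar\'e's recurrence theorem give $P(\mathcal G)=1$.

In (\ref{eqpalm}), let $G(\nu,u)$ be $1$ for $\nu\notin\mathcal G$ and $0$ otherwise. We find that $P$-almost every $\nu$ satisfies $\nu_{u,1}\in\mathcal G$ for $\nu$-almost every $u$. The conditions (\ref{equnif}) define a closed set of base points, so $\nu/\ell\in\U(\varphi,\alpha,A/\ell)$. At almost every $u$, the translate $\nu_{u,1}/\ell$ is a blow-up of $\nu/\ell$, and it clearly satisfies (\ref{eqH}). By Theorem \ref{thflat}, $\alpha$ is an integer and $\nu$ is flat of dimension $\alpha$.

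Thus every limit point of $P_{x,\varepsilon}$ gives mass zero to the closed set $\mathcal K\setminus\mathcal O$. Hence $P_{x,\varepsilon}(\mathcal K\setminus\mathcal O)\to0$.
\end{proof}

The following consequence applies in particular under (\ref{eqdens}). For the Euclidean norm, the integrality of $\alpha$ under such hypotheses on average densities goes back to Falconer and Springer \cite{FS} and Marstrand \cite{Mar2}.

\begin{corollary}
Let $N$ be any norm, let $\mu$ be finite, and put $\theta_x(r)=r^{-\alpha}\mu(B_N(x,r))$. Suppose that at each point of a set $E$ of positive measure, $0<\underline\Theta_N(x)\leq\overline\Theta_N(x)<\infty$ and $\Lambda_\varepsilon\theta_x$ converges to one of these two numbers. Then the conclusions of Theorem \ref{thscales} hold.
\end{corollary}
\begin{proof}
Let $c$ be the limit of $\Lambda_\varepsilon\theta_x$. Since $c$ is the lower or the upper limit of $\theta_x$, we have $\Lambda_\varepsilon|\theta_x-c|\to0$. The same is true for $\theta_x(s\,\cdot)$, for each $s\in(0,1)$. By (\ref{eqlayer}),
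$$D^\mu_{\varphi_N}(x,r)=\int_0^1s^\alpha\theta_x(sr)\dd s.$$
Dominated convergence now gives (\ref{eqmean}) with $\ell(x)=c/(\alpha+1)$.
\end{proof}

\subsection{Initial Singularities in Cauchy Problems}
Let $Q$ be a real homogeneous polynomial of even degree $d$, with $Q(i\xi)<0$ for $\xi\neq0$. Let $\varphi$ be the inverse Fourier transform of $e^{Q(i\xi)}$. For a finite measure $\mu$, the function $U(\cdot,\tau)=\mu\ast\varphi_{\tau^{1/d}}$ solves
$$\partial_\tau U=Q(\partial/\partial x)U,\qquad U(\cdot,0)=\mu.$$
The kernel $\varphi$ is a real even test function. In general it is neither radial nor positive. Theorem \ref{thkernel} shows that only finitely many power rates can occur.

\begin{corollary}
Suppose that, at each point of a set of positive $\mu$-measure, $\mu(B(x,r))=O(r^\alpha)$ and $U(x,\tau)\sim\ell(x)\tau^{-(n-\alpha)/d}$ as $\tau\to0^+$, with $\ell(x)\neq0$. Then $\alpha$ is an integer.
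\end{corollary}

\section{Further Extensions}\label{sext}

Convexity of the ball served only to make the kernel admissible. Let $N$ be even, positively homogeneous of degree one, and positive and $C^1$ away from the origin. Then $(1-N^2)_+^2$ is admissible, and (\ref{eqlayer}) holds for this kernel with $4s(1-s^2)\dd s$ in place of $\mathrm{d}s$. So Theorem \ref{thnorm} remains true for symmetric star bodies with a $C^1$ radial function.

We have not proved the analog of Preiss's rectifiability theorem, which would require control of the exceptional scales in Theorem \ref{thscales}. The Euclidean proof uses that a uniform measure which is flat at infinity is flat. Example \ref{exgraph}, with $g$ of compact support, shows that this fails for general norms.

\end{document}
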